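\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{\textbf{Recurrence or localization for vertex reinforced random walks
on $\Z$ with arbitrary monotone weight}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a vertex reinforced random walk on $\Z$ with any non-decreasing
weight is either almost surely recurrent or almost surely confined to a finite
interval. In particular, it is never transient. No condition on the growth or
the regularity of the weight is needed. We also give an explicit sufficient
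condition for each of the two behaviours. These conditions are complementary
as soon as a certain limit exists. Finally, we show that recurrence can occur
for weights as close to linear as one wishes.
\end{abstract}

\bigskip
\noindent{\small{\bf A.M.S. Classification.} 60K35; 60F20; 60G42}

\section{Introduction}

Let $(w(n),n\ge0)$ be a non-decreasing sequence of positive numbers. The vertex
reinforced random walk (VRRW) on $\Z$ with weight $w$ is the nearest neighbour
process $X$, started from $0$, which satisfies
\begin{equation}\label{transi}
\pp\{X_{n+1}=X_n\pm1\mid X_0,\ldots,X_n\}
=\frac{w(Z_n(X_n\pm1))}{w(Z_n(X_n-1))+w(Z_n(X_n+1))},
\end{equation}
where $Z_n(x):=\#\{0\le k\le n: X_k=x\}$. The walk \emph{localizes} if it
visits finitely many sites, and it is \emph{recurrent} if it visits every site
infinitely often.

The model goes back to Pemantle \cite{P}. With a linear weight, the walk
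localizes almost surely (Pemantle and Volkov \cite{PV}), and it ends up on five
sites (Tarr\`es \cite{T1}). Localization has since been established for
several classes of weights by Volkov \cite{V}, by Basdevant, Schapira and Singh
\cite{BSS1,BSS2} and by Schapira \cite{Sch2}. The paper \cite{BSS2} deals with
weights $w(n)=n/\ell(n)$, where $\ell$ is slowly varying, eventually
non-decreasing and unbounded. It shows that localization has probability one
or zero according to whether an index $i_\pm(w)$, defined by iterating an
integral operator, is finite or infinite.

Much less is known about the walks which do not localize. Volkov \cite{V}
ruled out localization for weights of order $n^\alpha$ with $\alpha<1$, and
asked for a zero-one law and for recurrence. For $\alpha<1/2$, the zero-one law
is due to Schapira \cite{Sch1}, and recurrence to Chen and Kozma \cite{CK} and
to Singh \cite{Si}, who only requires $w(n)=o(n^\alpha)$. Beyond this range,
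recurrence was conjectured in \cite{Sch1} under the sole bound
$w(n)=O(n^\alpha)$, $\alpha<1$, and in \cite{BSS2} for a weight which is
regularly varying with index $1$.

Behind these conjectures lies a general problem: are recurrence and
localization the only possible behaviours? For \emph{edge} reinforcement,
Davis \cite{Dav} gave a positive answer in 1990. The VRRW also moves according
to non-decreasing conductances, namely $w(Z_n(x))w(Z_n(x+1))$ on the edge
$\{x,x+1\}$. But an edge is now reinforced before it is crossed, and Davis'
martingale argument does not exclude a walk which escapes to infinity while
leaving larger and larger local times behind. Our main result solves this
problem.

\begin{theo}\label{dicho}
Let $w$ be any non-decreasing weight. Then either $X$ localizes almost surely,
or $X$ is recurrent almost surely.
\end{theo}

Thus the walk is never transient, and the set of sites visited infinitely often
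is never a half-line. Every result of localization with positive probability
becomes an almost sure one, and every result of non-localization becomes a
result of recurrence. For instance, all the walks of \cite{BSS2} with
$i_\pm(w)=\infty$ are recurrent.

To decide between the two cases, write $w(x):=w(\lfloor x\rfloor)$ for real
$x\ge0$ and set
$$
W(x):=\int_0^x\frac{du}{w(u)}.
$$
If $W$ is bounded, the walk oscillates between $0$ and $1$ forever with
probability $\frac12\prod_{k\ge1}(1+w(0)/w(k))^{-2}>0$, so it localizes almost
surely. For the other weights we have the following test.

\begin{theo}\label{test}
Let $w$ be a non-decreasing weight such that $W$ is unbounded.
\begin{itemize}
\item[(i)] The walk localizes almost surely if, for some $c>0$,
\begin{equation}\label{L}
\frac{w(n)W(n)}{n}\ \ge\ (\log W(n))^{c}\qquad\mbox{for all large $n$.}
\end{equation}
\item[(ii)] The walk is recurrent almost surely unless, for some $c>0$,
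\begin{equation}\label{Lint}
\log n\ \ge\ (\log W(n))^{1+c}\qquad\mbox{for all large $n$.}
\end{equation}
\end{itemize}
\end{theo}

The left-hand side of \eqref{L} is the derivative of $\log n$ with respect to
$\log W(n)$. Up to the value of $c$, the necessary condition \eqref{Lint} is
therefore the integrated form of the sufficient condition \eqref{L}, and only
oscillations of $w$ can separate them.

\begin{cor}\label{explicit}
Let $w$ be a non-decreasing weight.
\begin{itemize}
\item[(i)] Assume that $W$ is unbounded and that the limit
$$
\lambda(w):=\lim_{n\to\infty}\frac{\log\big(w(n)W(n)/n\big)}{\log\log W(n)}
\in[0,\infty]
$$
exists. Then $X$ localizes a.s.\ if $\lambda(w)>0$, and is recurrent a.s.\ if
$\lambda(w)=0$.
\item[(ii)] If $\liminf w(n)/n>0$, then $X$ localizes a.s.
\item[(iii)] If, for every $a<1$, the inequality $w(n)<n\exp(-\log^a n)$ holds
for infinitely many $n$, then $X$ is recurrent a.s.
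\end{itemize}
\end{cor}

For example, $\lambda(w)=(1-a)/a$ when $w(n)\sim n\exp(-\log^a n)$ with
$0<a<1$. These weights were shown to localize in \cite{BSS2}, so one cannot
replace ``every $a<1$'' by a fixed $a<1$ in (iii). On the other hand
$\lambda(w)=0$ when $w(n)\sim n\exp(-\log n/\log\log n)$, which is the weight
for which recurrence was conjectured in \cite{BSS2}. Part (iii) also contains
the conjectures of \cite{V,Sch1} in the case of monotone weights. Part (ii)
could be extracted from the criteria of \cite{BSS1,Sch2}. We state it because
it turns out to be optimal.

\begin{prop}\label{example}
For any positive sequence $\ell(n)\to\infty$, there is a non-decreasing weight
with $w(n)\ge n/\ell(n)$ for all large $n$ whose VRRW is almost surely
recurrent.
\end{prop}

In particular, increasing the weight can turn a localized walk into a
recurrent one, and no condition on the growth of $w$ alone can characterize
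localization.

\medskip

The proofs start from the monotone coupling which underlies \cite{BSS2} and
originates in Lemma 4.1 of \cite{T1}. All the walks are built from the same
uniform variables, attached to the successive visits of each site, and one
shows that a walk stays ``at the left'' of another. In \cite{BSS2} the walks
have the same starting point and different transition rules. Here they have the
same rule and different starting points. The event that the walk is bounded
from above is then monotone in the starting point, hence shift invariant,
hence trivial, and symmetry gives Theorem \ref{dicho}. Related comparisons
between walks driven by stacks of instructions appear in \cite{HS}, and
stationarity of the stacks is used in \cite{ABO} to prove a zero-one law for
excited random walks.

For Theorem \ref{test} (i), we follow \cite{BSS2} in studying a reflected walk
and bounding its local times one site after the other. The difficulty is that,
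for an irregular weight, nothing obvious prevents the most visited site from
drifting. We hold it in place by comparing the local times with their mirror
images, as in the method of moving planes \cite{GNN}. Part (ii) relies on an
argument in the spirit of the domino principle of \cite{Sch1}, applied at well
chosen scales.

\medskip

Section \ref{secprel} contains some facts about $W$ and about the martingales
of the walk. The coupling and the proof of Theorem \ref{dicho} are in Section
\ref{seccoupling}. The reflected walk is studied in Section \ref{secbar}, and
Theorem \ref{test} is proved in Section \ref{sectest}. Section
\ref{secexamples} gives the proofs of Corollary \ref{explicit} and Proposition
\ref{example}.

\section{Preliminaries: the function $W$ and the martingales}\label{secprel}

\subsection{Some consequences of condition \eqref{L}}

When $W$ is unbounded, set $\Gamma:=W^{-1}$ and $g:=w\circ\Gamma$. The function
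$\Gamma$ is convex, $\Gamma(0)=0$, and $g$ is its right derivative. We will
also use the bound $W(n)\ge n/w(n)$, which holds for any non-decreasing weight.

\begin{lem}\label{lemg}
Assume that $W$ is unbounded and that \eqref{L} holds with some $c\in(0,1]$.
\begin{itemize}
\item[(i)] For all large $v$ and all $\theta\in[v^{-1/2},0.7]$,
$$
g(\theta v)\le\theta^{(\log v)^c/9}\,g(v).
$$
\item[(ii)] The following series converge:
$$
\sum_{i\ge0}\frac1{w(i)^2},\qquad
\sum_{i\ge1}\frac{w(i)-w(i-1)}{w(i+w(i))\,w(i/2)}.
$$
\end{itemize}
\end{lem}

\begin{proof}
Let $n=\lfloor\Gamma(u)\rfloor$, so that $g(u)=w(n)$ and
$W(n)\le u\le W(n)+1/w(0)$. Then \eqref{L} gives, for large $u$,
\begin{equation}\label{logder}
\frac{g(u)}{\Gamma(u)}\ge\frac{(\log u)^c}{2u}.
\end{equation}
On $[\sqrt\theta\, v,v]$ we have $(\log u)^c\ge(\log v)^c/2$. Integrating
\eqref{logder} over this interval yields
$\Gamma(\sqrt\theta\,v)\le\theta^{(\log v)^c/8}\,\Gamma(v)$. Moreover
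$\sqrt\theta-\theta\ge\theta/6$ and $6\le\theta^{-6}$. By convexity,
$$
g(\theta v)\le\frac{\Gamma(\sqrt\theta\,v)}{(\sqrt\theta-\theta)v}
\le\theta^{(\log v)^c/8-7}\,\frac{\Gamma(v)}{v}
\le\theta^{(\log v)^c/8-7}\,g(v),
$$
which proves (i).

By \eqref{logder}, $\Gamma(u)\ge u^3$ for large $u$. Hence
$w(n)\ge n/W(n)\ge n^{2/3}$ for large $n$, and the first series converges. For
the second one, consider the sum of $(w(i)-w(i-1))/w(i+w(i))$ over
$m\le i<2m$. The terms with $w(i)\ge m$ have a denominator at least $w(2m)$,
so they contribute at most $1$. Each of the other terms is at most
$\log(w(i)/w(i-1))$, so for large $m$ they contribute at most $\log(m/w(0))$.
The block $m\le i<2m$ of the series is therefore $O(m^{-2/3}\log m)$, which is
summable over $m=1,2,4,\ldots$
\end{proof}

\subsection{Crossings and martingales}

For a nearest neighbour path $X$, write $w_k(x):=w(Z_k(x))$ and define
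$$
D_n^\pm(x):=\sum_{k<n}\ind{X_k=x,\,X_{k+1}=x\pm1},\qquad
Y_n^\pm(x):=\sum_{k<n}\frac{\ind{X_k=x,\,X_{k+1}=x\pm1}}{w_k(x\pm1)}.
$$
The crossings of an edge alternate in direction, so
\begin{equation}\label{flow}
D_n^+(x)-D_n^-(x+1)=\ind{X_n>x}-\ind{X_0>x}.
\end{equation}
A jump to $x$ at time $k$ increases $W(Z(x))$ by $1/w_k(x)$, so
\begin{equation}\label{eqW}
W(Z_n(x))-W(Z_0(x))=Y_n^+(x-1)+Y_n^-(x+1).
\end{equation}
The quantities $Y^\pm$ were introduced by Tarr\`es \cite{T1}, who observed that
$Y^+(x)-Y^-(x)$ is a martingale for the VRRW. This martingale need not
converge for a general weight, but the following bound always holds.

\begin{lem}\label{lemY}
For the VRRW and any $x\in\Z$, we have
$\sup_n\big(\frac12Y_n^-(x)-Y_n^+(x)\big)<\infty$ almost surely.
\end{lem}

\begin{proof}
Let $\beta:=w(0)/2$. We have $e^s\le1+3s/2$ on $[0,1/4]$ and
$e^{-s}\le1-3s/4$ on $[0,1/2]$. Hence, for $p,q\ge w(0)$,
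$$
p\,e^{\beta/(2p)}+q\,e^{-\beta/q}\le p+q.
$$
Taking $p=w_n(x-1)$ and $q=w_n(x+1)$, we see that
$\exp\big(\beta(\frac12Y_n^-(x)-Y_n^+(x))\big)$ is a positive supermartingale.
It is therefore almost surely bounded.
\end{proof}

\section{Coupling of walks with different starting points}\label{seccoupling}

\subsection{A comparison result}

Let $(U_i^x,\,x\in\Z,\,i\ge1)$ be independent uniform variables on $[0,1]$. For
$a\in\Z$, we define a walk $X^a$ as follows. It starts from $a$, and its local
times $Z_n$ count its own visits, including the one at time $0$. If its $i$-th
visit to $x$ takes place at time $n$, it jumps to $x+1$ when
\begin{equation}\label{rule}
U_i^x\le\frac{w(Z_n(x+1))}{w(Z_n(x-1))+w(Z_n(x+1))},
\end{equation}
and to $x-1$ otherwise. No variable is used twice by the same walk, so $X^a-a$
is a VRRW with weight $w$.

In this subsection we fix $a\le b$ and a realization of the variables $U_i^x$.
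We write $X=X^a$ and $X'=X^b$, and a prime marks the quantities related to
$X'$. Let $\sigma(x,k)\in\N\cup\{\infty\}$ be the time of the $k$-th visit of
$X$ to $x$.

\begin{lem}\label{coupling}
Suppose that $n=\sigma(x,k)$ and $m=\sigma'(x,k)$ are both finite. Then
\begin{equation}\label{c1}
Z_n(x+1)\le Z'_m(x+1),\qquad Z_n(x-1)\ge Z'_m(x-1),
\end{equation}
and
\begin{equation}\label{c2}
X_{n+1}=x+1\quad\Longrightarrow\quad X'_{m+1}=x+1.
\end{equation}
\end{lem}

\begin{proof}
Since $w$ is non-decreasing, \eqref{c1} and \eqref{rule} imply \eqref{c2}. We
prove \eqref{c1} by induction on $n$. We may thus assume that \eqref{c2} holds
for every pair $(y,l)$ with $\sigma(y,l)<n$ and $\sigma'(y,l)<\infty$.

Applying this to the first $k-1$ visits to $x$, we get
$D_n^+(x)\le D'^+_m(x)$ and $D_n^-(x)\ge D'^-_m(x)$. As $X_n=X'_m=x$ and
$a\le b$, identity \eqref{flow} gives
\begin{align}
D_n^-(x+1)&=D_n^+(x)+\ind{a>x}\le D'^+_m(x)+\ind{b>x}=D'^-_m(x+1),\label{c3}\\
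D_n^+(x-1)&=D_n^-(x)+\ind{a<x}\ge D'^-_m(x)+\ind{b<x}=D'^+_m(x-1).\label{c4}
\end{align}

Suppose that $Z_n(x+1)>j:=Z'_m(x+1)$. For $l\le j$, the induction hypothesis
applies to $(x+1,l)$: if $X'$ jumps to the left at its $l$-th visit to $x+1$,
then so does $X$. In addition, the last visit of $X$ to $x+1$ before time $n$
has rank larger than $j$, and it is followed by a jump to the left because
$X_n=x$. Hence $D_n^-(x+1)>D'^-_m(x+1)$, which contradicts \eqref{c3}.

Suppose now that $j:=Z_n(x-1)<Z'_m(x-1)$. For $l\le j$, the induction
hypothesis applies to $(x-1,l)$: if $X$ jumps to the right at its $l$-th visit
to $x-1$, then so does $X'$. The last visit of $X'$ to $x-1$ before time $m$
has rank larger than $j$ and is followed by a jump to the right. Hence
$D'^+_m(x-1)>D_n^+(x-1)$, which contradicts \eqref{c4}.
\end{proof}

The next statement is the analogue of Corollary 3.4 of \cite{BSS2} for
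distinct starting points.

\begin{cor}\label{corsup}
We have $\sup_nX_n\le\sup_nX'_n$.
\end{cor}

\begin{proof}
We may assume that $s:=\sup_nX'_n$ is finite. Let
$x_0:=\liminf_nX'_n\in[-\infty,s]$. We claim that
\begin{equation}\label{claim}
Z_\infty(x)\le Z'_\infty(x)\qquad\mbox{for every integer $x\ge x_0$.}
\end{equation}
This is enough: $X$ then starts from $a\le s$ and never visits $s+1$.

If \eqref{claim} fails, let $n$ be the first time at which $x:=X_n$ satisfies
$x\ge x_0$ and $Z_n(x)>Z'_\infty(x)$. Then $X'$ visits $x$ finitely often. It
follows that $x-1\ge x_0$, and that $X'$ eventually stays strictly to the left
of $x$.

Each visit of $X'$ to $x$ corresponds to a visit of $X$ of the same rank,
strictly before time $n$. So \eqref{c2} gives $D_n^-(x)\ge D'^-_\infty(x)$. By
minimality of $n$ we have $Z_n(x-1)\le Z'_\infty(x-1)$, so \eqref{c2} also
gives $D_n^+(x-1)\le D'^+_\infty(x-1)$. Using \eqref{flow} for both walks,
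$$
\ind{a<x}=D_n^+(x-1)-D_n^-(x)\le D'^+_\infty(x-1)-D'^-_\infty(x)=-\ind{b\ge x}.
$$
This forces $b<x\le a$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{dicho}}

Let $\Theta$ be the shift defined by $(\Theta U)_i^x=U_i^{x+1}$. It preserves
the law of $U$, and it is ergodic because the sequences $(U_i^x)_{i\ge1}$,
$x\in\Z$, are i.i.d. Consider the events
$$
E_a:=\Big\{\sup_nX_n^a<\infty\Big\}.
$$
Since $X^1(U)=1+X^0(\Theta U)$, we have $E_1=\Theta^{-1}E_0$, so $E_0$ and
$E_1$ have the same probability. By Corollary \ref{corsup}, $E_1\subset E_0$.
Thus $E_0$ and $\Theta^{-1}E_0$ differ by a null set, and
$\pp\{E_0\}\in\{0,1\}$ by ergodicity.

The processes $X^0$ and $-X^0$ have the same law, so
$\pp\{\inf_nX_n^0>-\infty\}=\pp\{E_0\}$. If this probability is $1$, the range
is a.s.\ finite. If it is $0$, then $\limsup X^0_n=+\infty$ and
$\liminf X^0_n=-\infty$ a.s., and the walk visits every site infinitely often.
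\qed

\begin{rem}
The special form of \eqref{transi} played no role. Theorem \ref{dicho} holds,
with the same proof, for any walk which jumps from $x$ to $x+1$ with
probability $p(Z_n(x-1),Z_n(x),Z_n(x+1))$, provided that $p(i,k,j)$ is
non-increasing in $i$ and non-decreasing in $j$, and that
$p(i,k,j)+p(j,k,i)=1$.
\end{rem}

\section{The reflected walk $\bar X$}\label{secbar}

Throughout this section, $W$ is unbounded and \eqref{L} holds. Decreasing $c$
if necessary, we assume that $1/c$ is an integer. We set
$$
K:=2+2/c\ge4,\qquad I:=\{-K,\ldots,K\}.
$$
Given integers $\nu_1>\cdots>\nu_K\ge1$, let $\pi$ be a path from $0$ to $0$
inside $I$ which crosses each of the edges $\{j-1,j\}$ and $\{-j,-j+1\}$
exactly $\nu_j$ times in each direction. With $\nu_{K+1}:=0$, its local times
are
$$
z(0)=2\nu_1+1,\qquad z(\pm j)=\nu_j+\nu_{j+1}\quad(1\le j\le K).
$$
Let $\bar X$ be the walk on $I$ which starts from $0$, follows the rule
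\eqref{transi} in the interior of $I$, is reflected at $\pm K$, and has local
times
$$
Z_n(x):=z(x)+\#\{1\le k\le n:\bar X_k=x\}.
$$
In this section the symbols $Z$, $w_n$ and $Y^\pm$ refer to $\bar X$, and
$u_n(x):=W(Z_n(x))$, so that $w_n(x)=g(u_n(x))$. Our goal is the following.

\begin{prop}\label{propbar}
The integers $\nu_j$ can be chosen so that
$$
\pp\{Y_\infty^-(K)+Y_\infty^+(-K)<\infty\}\ge1/2.
$$
\end{prop}

\subsection{A common clock}

Write $\Delta A_n:=A_{n+1}-A_n$. We measure time by means of the visits to the
origin, and define
$$
\Delta t_k:=\frac{\ind{\bar X_k=0}}{w_k(0)\,(w_k(-1)+w_k(1))},\qquad
T_n(x):=\sum_{k<n}w_k(x)\,\Delta t_k\quad(x\in I),
$$
with $T_n(\pm(K+1)):=0$. We are going to show that $Y^\pm(x)$ stays close to
$T(x)$. In view of \eqref{eqW}, the walk then behaves like a bounded
perturbation of the system $dT(x)=g(T(x-1)+T(x+1))\,dt$, which is symmetric and
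preserves order.

Say that the local times are \emph{ordered} at time $n$ if
\begin{equation}\label{order}
u_n(x)\ge u_n(y)+1\quad\mbox{for all $x,y\in I$ of the same parity with
$|x|<|y|$.}
\end{equation}
Let $\tau$ be the first time at which this fails.

\begin{lem}\label{clock}
If $\nu_K$ is larger than a constant depending only on $w$ and $K$, then the
following event $\mathcal G$ has probability at least $1/2$:
$$
|Y_n^\pm(y)-T_n(y)|\le2K\quad\mbox{for all $n\le\tau$, whenever $y$ and
$y\pm1$ belong to $I$.}
$$
\end{lem}

\begin{proof}
We treat $y\ge0$, the other case being symmetric. All the local times on $I$
are at least $\nu_K$. Set $\varepsilon:=\sum_{i\ge\nu_K}w(i)^{-2}$. The squares
of the jumps of any of the processes $Y^\pm(y)$ add up to at most
$\varepsilon$. Therefore the martingales
\begin{equation}\label{mart0}
Y^\pm(0)-T(0)\qquad\mbox{and}\qquad Y^+(y)-Y^-(y)\quad(1\le y<K)
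\end{equation}
have second moments at most $2\varepsilon$.

Now fix $1\le y\le K$. For $1\le j\le y$, let
$$
q_k(j):=\frac{w_k(y)}{w_k(j-1)\,w_k(j)}.
$$
Let $P_n^+(j)$ be the sum of $q_k(j)$ over the times $k<n$ at which $\bar X$
jumps from $j-1$ to $j$, and let $P_n^-(j)$ be the same sum for the jumps from
$j$ to $j-1$. Since $P^-(y)=Y^-(y)$, we have
\begin{equation}\label{decomp}
\begin{split}
Y^-(y)-T(y)={}&\big(P^+(1)-T(y)\big)+\sum_{j=1}^{y-1}\big(P^+(j+1)-P^-(j)\big)\\
&-\sum_{j=1}^{y}\big(P^+(j)-P^-(j)\big).
\end{split}
\end{equation}
By \eqref{transi}, the process $T(y)$ is the compensator of $P^+(1)$, and
$P^+(j+1)-P^-(j)$ is a martingale for $1\le j<y$.

Fix $j$. Let $a$ be the endpoint of the edge $\{j-1,j\}$ which has the parity
of $y$, and let $b$ be the other endpoint. For $k<\tau$ we have
$w_k(y)\le w_k(a)$, hence $q_k(j)\le1/w_k(b)$. A given value of $Z(b)$ is seen
at no more than two crossings of the edge. So the sum of $q_k(j)^2$ over the
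crossings made before $\tau$ is at most $2\varepsilon$. It follows that the
martingales on the first line of \eqref{decomp}, stopped at $\tau$, have second
moments at most $4\varepsilon$. By Lemma \ref{lemg}, $\varepsilon\to0$ as
$\nu_K\to\infty$. Doob's inequality then shows that, for large $\nu_K$ and with
probability at least $1/2$, all these martingales, those in \eqref{mart0}, and
their mirror images stay in $[-1,1]$ up to time $\tau$.

It remains to bound $P_n^+(j)-P_n^-(j)$ for $n\le\tau$. This is an alternating
sum $q_{k_1}(j)-q_{k_2}(j)+\cdots$ over the successive crossing times of the
edge. Its absolute value is at most $q_{k_1}(j)\le1/w(\nu_K)$ plus the total
upward variation of $(q_k(j))_{k<\tau}$. If $j=y$, this sequence is
non-increasing. If $j<y$, it can only increase at a time $k$ when $Z(y)$ passes
from some value $i-1$ to $i$, and then by at most
$$
\frac{w(i)-w(i-1)}{w_k(a)\,w_k(b)}.
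$$
In that case $a<y$, so \eqref{order} gives
$1\le W(Z_k(a))-W(i)\le(Z_k(a)-i)/w(i)$, that is $Z_k(a)\ge i+w(i)$. Next,
$Z_k$ is the local time of a path started from $0$, along which every visit to
$y$ is preceded by a visit to a neighbour of $y$. Together with \eqref{order},
this gives
$$
i\le Z_k(y-1)+Z_k(y+1)\le2Z_k(y-1)\le2Z_k(b).
$$
The upward variation is thus bounded by the sum over $i>\nu_K$ of the terms of
the second series in Lemma \ref{lemg} (ii). Hence $|P_n^+(j)-P_n^-(j)|\le1$ for
all $n\le\tau$, provided that $\nu_K$ is large.

The right-hand side of \eqref{decomp} has $2y$ terms, and for $y<K$ one more
term is needed to pass from $Y^-(y)$ to $Y^+(y)$. This gives the bound $2K$.
\end{proof}

We can now choose the integers $\nu_j$. First take $\nu_K$ so large that Lemma
\ref{clock} applies and $W(\nu_K)\ge4K$. Then choose $\nu_{K-1},\ldots,\nu_1$
in this order so that
\begin{equation}\label{margin}
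W(\nu_j)\ge W(2\nu_{j+1})+8K+1.
\end{equation}
Set $V_n:=\max_{x\in I}u_n(x)$. Since $u_0(2)$ does not depend on $\nu_1$,
Lemma \ref{lemg} (i) allows us to increase $\nu_1$ until
\begin{equation}\label{start}
u_0(2)+4K\le\frac{V_0}{10}\qquad\mbox{and}\qquad
g(0.7\,v)\le\frac{g(v)}{20}\quad\mbox{for all $v\ge V_0$.}
\end{equation}

\begin{lem}\label{planes}
On $\mathcal G$ we have $\tau=\infty$ and, for all $n\ge0$,
\begin{align}
&|u_n(x)-u_0(x)-T_n(x-1)-T_n(x+1)|\le4K\quad\mbox{for $x\in I$,}\label{approx}\\
&T_n(x)\ge T_n(y)\quad\mbox{for $x,y$ of the same parity with
$|x|<|y|\le K+1$.}\label{orderT}
\end{align}
\end{lem}

\begin{proof}
Let $n\le\tau$ be finite. Then \eqref{approx} follows from \eqref{eqW} and the
definition of $\mathcal G$, and \eqref{orderT} holds because
$w_k(x)\ge w_k(y)$ for $k<\tau$.

Take $x,y\in I$ of the same parity with $|x|<|y|$, say with $y>0$. The
reflection which exchanges $x$ and $y$ maps $x-1$ to $y+1$ and $x+1$ to $y-1$.
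We have $|x-1|<y+1$, and either $x+1=y-1$ or $|x+1|<y-1$. By \eqref{orderT},
$$
T_n(x-1)+T_n(x+1)\ge T_n(y+1)+T_n(y-1).
$$
Moreover $z(x)\ge\nu_{y-1}$ and $z(y)\le2\nu_y$. So \eqref{approx} and
\eqref{margin} yield
$$
u_n(x)-u_n(y)\ge u_0(x)-u_0(y)-8K\ge1.
$$
The local times are thus ordered at time $n$, which shows that $\tau=\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{propbar}}

We fix a trajectory in $\mathcal G$ and show that $T_\infty(\pm K)<\infty$. The
constants $C$ below may depend on the trajectory, but not on $n$. Set
$$
S_n:=T_n(-1)+T_n(0)+T_n(1).
$$
The increments of $S$ are at most $2/w(0)$. By \eqref{order}, the maximum $V_n$
is attained in $\{-1,0,1\}$, so $\Delta S_n\ge g(V_n)\Delta t_n$. Consequently
\begin{equation}\label{incr}
\Delta T_n(x)\le\frac{g(u_n(x))}{g(V_n)}\,\Delta S_n\qquad(x\in I).
\end{equation}
Since $u_0\ge4K$ on $I$, \eqref{approx} gives $T_n(x-1)+T_n(x+1)\le V_n$ for
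every $x\in I$. Using also \eqref{orderT}, we get
\begin{equation}\label{SV}
T_n(\pm2)\le V_n/2,\qquad S_n\le2V_n,\qquad V_n\le C+2S_n.
\end{equation}
As $V_n\to\infty$, we also have $S_n\to\infty$.

\medskip
\noindent\emph{Step 1: a first drop.} We show by induction on $n$ that
$T_n(x)\le S_n/20$ for $|x|\in\{3,4\}$. This is clear for $n=0$. If it holds at
time $n$, then $T_n(x)\le V_n/10$ for these sites. Note that
$u_0(x)\le u_0(2)$ for $|x|\ge2$. Hence \eqref{start}, \eqref{approx},
\eqref{orderT} and \eqref{SV} give
\begin{equation}\label{drop}
\begin{split}
u_n(\pm3)&\le V_n/10+T_n(\pm2)+T_n(\pm4)\le0.7\,V_n,\\
u_n(\pm4)&\le V_n/10+2T_n(\pm3)\le0.7\,V_n.
\end{split}
\end{equation}
By \eqref{incr} and \eqref{start}, $\Delta T_n(x)\le\Delta S_n/20$ for
$|x|\in\{3,4\}$, which completes the induction. In particular, \eqref{drop}
holds for every $n$.

\medskip
\noindent\emph{Step 2: from one site to the next.} For $3\le j\le K$, let
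$$
\gamma_j:=(j-2)c/2,\qquad\delta_j(s):=\exp\big(-(\log s)^{\gamma_j}\big)
\quad(s\ge1).
$$
Thus $\gamma_j<1$ for $j<K$, and $\gamma_K=1$. We prove by induction on $j$
that
\begin{equation}\label{Hj}
g(u_n(\pm j))\le\delta_j(V_n)^2\,g(V_n)\qquad\mbox{for all large $n$.}
\end{equation}
For $j=3$, this follows from \eqref{drop} and Lemma \ref{lemg} (i) with
$\theta=0.7$. Assume that \eqref{Hj} holds for some $j\le K$. Since
$V_n\ge S_{n+1}/3$ for large $n$, and since $\delta_j$ is decreasing,
\eqref{incr} gives
\begin{equation}\label{Tj}
T_n(\pm j)\le C+\int_3^{S_n}\delta_j(s/3)^2\,ds.
\end{equation}
If $j<K$, then $\delta_j$ is slowly varying and tends to $0$. By Karamata's
theorem \cite[Proposition 1.5.8]{BGT}, the integral is equivalent to
$S_n\delta_j(S_n)^2$. In view of \eqref{SV}, this is $o(V_n\delta_j(V_n))$.
Since $V_n\delta_j(V_n)\to\infty$, \eqref{approx} and \eqref{orderT} show that,
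for large $n$,
$$
u_n(\pm(j+1))\le C+2T_n(\pm j)\le\delta_j(V_n)\,V_n.
$$
Lemma \ref{lemg} (i) applies with $\theta=\delta_j(V_n)$ and yields, for large
$n$,
$$
\frac{g(u_n(\pm(j+1)))}{g(V_n)}
\le\exp\Big(-\frac19(\log V_n)^{\gamma_j+c}\Big)\le\delta_{j+1}(V_n)^2.
$$
This is \eqref{Hj} for $j+1$.

Finally $\delta_K(s)^2=s^{-2}$ is integrable, so \eqref{Tj} gives
$T_\infty(\pm K)<\infty$. By the definition of $\mathcal G$, both
$Y_\infty^-(K)$ and $Y_\infty^+(-K)$ are finite. \qed

\section{The VRRW $X$: proof of Theorem \ref{test}}\label{sectest}

\subsection{Localization}

Assume \eqref{L}, and take $K$ and $\pi$ as in Proposition \ref{propbar}. The
walk $X$ starts by following $\pi$ with positive probability. Conditionally on
this event, and as long as it stays in $I$, it has the transition probabilities
of $\bar X$ except at $\pm K$. There it jumps inwards with probability
$(1+w(0)/w_k(\pm(K-1)))^{-1}$ instead of $1$. Summing over the paths of a given
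length, and letting this length tend to infinity, we find
\begin{align*}
\pp\{X\mbox{ never leaves }I\mid X\mbox{ starts with }\pi\}
&=\E\Big[\prod_{k:\,|\bar X_k|=K}
\Big(1+\frac{w(0)}{w_k(\bar X_{k+1})}\Big)^{-1}\Big]\\
&\ge\E\Big[e^{-w(0)\,(Y_\infty^-(K)+Y_\infty^+(-K))}\Big],
\end{align*}
where the expectations refer to $\bar X$. The last one is positive by
Proposition \ref{propbar}. So $X$ localizes with positive probability, hence
almost surely by Theorem \ref{dicho}. This proves (i). \qed

\subsection{Recurrence}

From now on, all the notation refers to $X$ again. The next lemma turns
localization into a deterministic constraint on $w$.

\begin{lem}\label{domino}
Assume that $X$ localizes with positive probability. Then there exist $C>0$
and an integer $d\ge1$ with the following property. For any integer $k\ge6$,
there are no positive numbers $m_0,\ldots,m_d$ such that $m_0\le k/3$ and
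\begin{equation}\label{chain}
W(m_{j+1})\le\frac{m_j}{2w(k-1)}-C\qquad\mbox{for $0\le j<d$.}
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lemY}, there exist a trajectory with finite range and a constant
$C'>0$ such that $Y_n^+(x)\ge\frac12Y_n^-(x)-C'$ for all $n$ and $x$. Let $d$
be the number of sites in its range, and let $C:=C'+1/(2w(0))$.

Given $k\ge6$, let $n$ be the first time at which some site has local time $k$,
and write $N(x):=D_n^+(x)$. Every jump made before time $n$ leads to a site
whose local time, just before the jump, is at most $k-1$. With \eqref{flow},
this gives
$$
Y_n^-(x+1)\ge\frac{N(x)-1}{w(k-1)}.
$$
Before the $i$-th jump from $x+1$ to $x+2$, the site $x+2$ has been visited at
least $i-1$ times, so $Y_n^+(x+1)\le W(N(x+1))$. Therefore
\begin{equation}\label{step}
W(N(x+1))\ge\frac{N(x)}{2w(k-1)}-C\qquad\mbox{for all $x\in\Z$.}
\end{equation}
The site $X_n$ has been entered at least $k-1$ times, so
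$N(X_n-1)+N(X_n)\ge k-2$ by \eqref{flow}. Hence $N(x_0)\ge k/3$ for some $x_0$.
If $m_0,\ldots,m_d$ were as in the statement, \eqref{step} would give
$N(x_0+j)\ge m_j>0$ for $0\le j\le d$. The range would then contain more than
$d$ sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{test} (ii)]
Suppose that $X$ is not a.s.\ recurrent. By Theorem \ref{dicho} it localizes,
and Lemma \ref{domino} provides $C$ and $d$. We must prove \eqref{Lint}. We
apply the lemma at a scale chosen as in the construction of P\'olya peaks (see
\cite[Section 2.5]{BGT}).

For large $n$, set
$$
\rho:=\frac{\log W(n)}{2\log n}.
$$
Since $W(n)\le n/w(0)$, we have $0<\rho\le1$. Let $k$ maximize $W(m)/m^\rho$
over the integers $1\le m\le n$. Then
\begin{equation}\label{Wk}
W(k)\ge W(n)/n^\rho=W(n)^{1/2},
\end{equation}
so $k\ge6$ when $n$ is large. Moreover
\begin{equation}\label{peak}
W(\theta k)\le\theta^\rho\,W(k)\qquad\mbox{for all $\theta\in[0,1]$.}
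\end{equation}
Indeed, this is true when $\theta k$ is an integer, and between consecutive
integers $W$ is linear while $\theta\mapsto\theta^\rho$ is concave. In
particular,
\begin{equation}\label{slope}
\frac1{w(k-1)}=W(k)-W(k-1)\ge\big(1-(1-1/k)^\rho\big)W(k)\ge\frac{\rho\,W(k)}k.
\end{equation}

Define a decreasing sequence by $\theta_0:=1/3$ and
$\theta_{j+1}:=(\rho\theta_j/4)^{1/\rho}$, and let $m_j:=\theta_jk$. By
\eqref{peak} and \eqref{slope},
$$
W(m_{j+1})\le\frac{\rho\theta_j}4W(k)
\le\frac{m_j}{2w(k-1)}-\frac{\rho\theta_j}4W(k).
$$
Since \eqref{chain} cannot hold, we must have
$$
\theta_d^{\,\rho}\,W(k)=\frac{\rho\theta_{d-1}}4W(k)<C.
$$
On the other hand,
$\log(1/\theta_{j+1})\le(\log(1/\theta_j)+4/\rho)/\rho$, so by induction
$\log(1/\theta_j)\le4(j+1)\rho^{-j-1}$. With \eqref{Wk}, we obtain
$$
\frac12\log W(n)\le\log C+4(d+1)\Big(\frac{2\log n}{\log W(n)}\Big)^d.
$$
Thus $(\log W(n))^{d+1}=O((\log n)^d)$, and \eqref{Lint} holds for any
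$c\in(0,1/d)$.
\end{proof}

\section{Regular and irregular weights}\label{secexamples}

\begin{proof}[Proof of Corollary \ref{explicit}]
(i) If $\lambda(w)>0$, then \eqref{L} holds for any $c\in(0,\lambda(w))$.
Suppose that $\lambda(w)=0$ and fix $c>0$. For large $u$, with
$n=\lfloor\Gamma(u)\rfloor$,
$$
u\,g(u)\le2W(n)w(n)\le2n(\log W(n))^c\le2\Gamma(u)(\log u)^c.
$$
Integrating $g/\Gamma$, we get $\log\Gamma(u)=O((\log u)^{1+c})$, that is
$\log n=O((\log W(n))^{1+c})$. As this is true for every $c>0$, condition
\eqref{Lint} fails and the walk is recurrent.

(ii) The case where $W$ is bounded was settled in the introduction. Otherwise
$w(n)W(n)/n$ is at least a constant multiple of $W(n)$, and \eqref{L} holds.

(iii) Since $W(n)\ge n/w(n)$, for every $a<1$ we have $\log W(n)>\log^an$
infinitely often. Hence $W$ is unbounded and \eqref{Lint} fails.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
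Let $k_0:=0$. Choose integers $1\le k_1<k_2<\cdots$ such that, for every
$j\ge1$, we have $k_j\ge jk_{j-1}$ and $\ell(n)\ge(j+1)!$ for all $n\ge k_j$.
Define
$$
w(n):=\frac{k_j}{j!}\qquad\mbox{for $k_{j-1}\le n<k_j$.}
$$
This weight is non-decreasing, and $w(n)\ge n/\ell(n)$ for $n\ge k_1$. Since
$W(k_{j-1})\le\sum_{i=1}^{j-1}i!\le2(j-1)!$, we have
$$
W(m)\le2(j-1)!+j!\,\frac m{k_j}\qquad\mbox{for $0\le m\le k_j$.}
$$
Fix any $C$ and $d$. Take $k=k_j$ and $m_i:=3^{-i-1}k_j$. If $j$ is large
enough, then for all $0\le i<d$,
$$
W(m_{i+1})\le2(j-1)!+3^{-i-2}j!\le\frac{3^{-i-1}j!}2-C=\frac{m_i}{2w(k-1)}-C.
$$
By Lemma \ref{domino}, the walk localizes with probability zero. By Theorem
\ref{dicho}, it is almost surely recurrent.
\end{proof}

Two questions remain open. First, there are weights which satisfy \eqref{Lint}
but not \eqref{L}. Theorem \ref{dicho} applies to them, but we have no explicit
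criterion which tells, for all of them, which of the two behaviours occurs.
Second, the monotonicity of $w$ is essential in Lemma \ref{coupling}, and our
results say nothing about non-monotone weights.

\end{document}
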